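\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\Dual}{\mathrm{Dual}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Combinatorial Minimum Cost Flow in Near-Linear Time on Dense Graphs\\ and Almost-Linear Time on All Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an augmenting-path algorithm for exact minimum-cost flow that runs in $\tO(n^2)$ time. This improves the $n^{2+o(1)}$ bound of Haeupler, Jiang and Saranurak and is optimal on dense graphs up to polylogarithmic factors. For graphs of every density, we give an $m^{1+o(1)}$-time algorithm that uses no interior-point method. Such an algorithm was known only for maximum flow, by work of Li and Wice.

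Both results rest on a black-box reduction from exact minimum-cost flow to a bicriteria problem in which the value \emph{and the cost} of the flow may be off by large factors. Our $\tO(n^2)$ algorithm solves this problem by learning one acyclic subgraph that carries a cheap flow. It does so by running Dijkstra's algorithm $\tO(n)$ times on random subgraphs with $\tO(n)$ edges.
\end{abstract}

\section{Introduction}

An instance of minimum-cost flow (MCF) is a directed graph $G=(V,E)$ with $n$ vertices and $m$ edges, capacities $U$, costs $\ell$, and a demand vector $D$. The task is to route $D$ within the capacities as cheaply as possible. We assume throughout that all input numbers are polynomially bounded integers, and $\tO$ hides factors polylogarithmic in $n$.

The classical algorithms push flow through the residual graph and take $\tO(mn)$ time \cite{GT90}. Interior-point methods (IPMs) are much faster, reaching $\tO(m+n^{1.5})$ \cite{BLL21} and $m^{1+o(1)}$ \cite{CKL22,BCK24}; see \cite{KMPS26} for a recent simplification.

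Two lines of work have sought comparable bounds without IPMs. The first uses augmenting paths on dense graphs. It gave $n^{2+o(1)}$ time for bipartite matching \cite{CK24} and maximum flow \cite{BBST24}, and then $\tO(n^2)$ for maximum flow \cite{BBLST25}. Haeupler, Jiang and Saranurak \cite{HJS26} recently brought costs into this line with a randomized $n^{2+o(1)}$ algorithm for MCF. Their subpolynomial overhead comes from length-constrained expander hierarchies, path covers and recursive DAG projections. The second line starts from the balancing weights of Li \cite{Li26}. It led to $n^{2+o(1)}$ time for general matching \cite{LLZ26} and to an IPM-free $m^{1+o(1)}$ algorithm for maximum flow \cite{LW26}, but does not treat costs.

Maximum flow is thus ahead of MCF in both lines. Can costs be handled at only a polylogarithmic price on dense graphs? Can they be handled in almost-linear time on sparse graphs?

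\paragraph{Our results: closing both gaps.}
The answer to both questions is yes.

\begin{theorem}\label{thm:dense}
There is a Las Vegas augmenting-path algorithm that computes a minimum-cost flow in $\tO(m+n^2)$ time with high probability.
\end{theorem}

On simple graphs this is $\tO(n^2)$. The algorithm changes the flow only by saturating or emptying edges according to their reduced costs, and by augmenting along residual paths. Besides textbook tools, it uses the weighted push-relabel algorithm of \cite{BBST24} and a decomposition of unweighted undirected graphs into expanders.

\begin{theorem}\label{thm:sparse}
A minimum-cost flow can be computed in $m^{1+o(1)}$ time without an interior-point method. One version of the algorithm is Las Vegas and uses only shifts of potentials across cuts, combinatorial data structures, and augmenting paths in undirected graphs. A second version is deterministic and replaces these augmenting paths by Sherman's first-order method.
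\end{theorem}

Neither theorem is faster than the best IPMs. To our knowledge they are the fastest algorithms that avoid them. Theorem~\ref{thm:sparse} is combinatorial only in the broader sense of \cite{Li26}: it calls the dynamic min-ratio cut data structure of \cite{BCK24}, and its inner routines work on undirected graphs. We do not know how to reach $m^{1+o(1)}$ with directed augmenting paths alone, nor how to derandomize Theorem~\ref{thm:dense}.

\paragraph{Our approach: exact MCF from crude short flows.}
A \emph{$(\kappa,\lambda)$-short-flow oracle} is given non-negative lengths and a target value $F$. It either routes $F/\kappa$ units at average length at most $\lambda$, or returns a dual solution showing that $F$ units cannot be routed at average length below $1/2$ (Definition~\ref{def:oracle}). The proof of Theorem~\ref{thm:dense} has three parts.
\begin{enumerate}
\item \textbf{Exact-to-Bicriteria Reduction.} Exact MCF needs only $\tO(\kappa\lambda)$ calls to such an oracle.
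\item \textbf{Short Paths from Sparse Samples.} In a dense directed graph whose lengths increase adaptively, short $s$--$t$ paths can be found in $\tO(n)$ amortized time each.
\item \textbf{Learning a DAG.} After the capacities are randomly rounded, $\tO(n)$ such paths reveal a vertex order whose forward edges carry a short flow under the true capacities. Weighted push-relabel then finds such a flow.
\end{enumerate}
The first part also underlies Theorem~\ref{thm:sparse}.

\begin{theorem}\label{thm:reduction}
Exact MCF reduces deterministically to $O(\kappa\lambda\log^3 n)$ calls to a $(\kappa,\lambda)$-short-flow oracle on graphs with $n+2$ vertices and at most $2m+n$ edges, with $\tO(m)$ additional time per call.
\end{theorem}

The reduction of \cite{HJS26} needs an oracle whose cost is accurate to a factor $1+1/n^{o(1)}$. In Theorem~\ref{thm:reduction}, a polylogarithmic error in the cost increases the number of calls only polylogarithmically.

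\section{Overview}

\subsection{Exact-to-Bicriteria Reduction}

As in successive approximation \cite{GT90} and in the boosting of \cite{HJS26}, we saturate the edges of negative reduced cost and then route the resulting excess. Let $\Gamma$ bound the distance of the current dual solution from the optimum, and let $F$ be the excess. We ask the oracle for a flow whose average reduced cost is far below $\Gamma/F$. If it keeps succeeding, we obtain a feasible flow with duality gap $\Gamma/2$, even though every answer may be $\lambda$ times too long. If it fails once, its certificate improves the dual by $\Gamma/\tO(\lambda)$, and we discard the partial flow. Because either outcome is progress, the primal and dual answers never have to match.

\subsection{Short Paths from Sparse Samples}

We keep vertex potentials and group the edges by the magnitude of their slack. Each group is split into undirected expanders, and each vertex samples a few edges from each of its expanders. If Dijkstra's algorithm finds a path of small slack in the sample, we return it. Otherwise we raise the potentials beyond a random distance level by one.

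This raise may tighten unsampled edges. However, if the edges being tightened formed a noticeable part of a cut in an expander, one of them would have been sampled. So, up to a small additive term, many more edges are loosened than tightened. An energy that is logarithmic in positive slack and exponential in negative slack then bounds both the bookkeeping and the violation of dual feasibility.

Weighting an edge by its inverse slack, and the logarithmic energy, are ideas of Li \cite{Li26}. A stochastic variant appears in \cite{LLZ26}. These works find paths without regard to length and lose a factor $n^{o(1)}$. What is new here is the handling of lengths and the polylogarithmic overhead: we never balance all cuts, but let a shortest-path computation choose the cut. Sampling by degree in expanders goes back to \cite{ST11}, and using expanders to detect changing slacks to \cite{BLN20}.

\subsection{Learning a DAG}

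With general capacities, $\tO(n)$ paths cannot carry a constant fraction of the flow. So we round capacities at random to multiples of $F/\tO(n)$, in the spirit of Karger \cite{Kar99}, and pack $\tO(n)$ paths by doubling lengths \cite{GK07,CK24}. The resulting flow may violate the true capacities badly, and we keep only its topological order. There are just $\exp(\tO(n))$ pairs of an order and a dual solution, so rounding approximately preserves all their values at once. By duality, the forward edges carry a short flow under the true capacities too.

For Theorem~\ref{thm:sparse} we implement the oracle differently, by adding lengths to the balancing algorithm of Li and Wice \cite{LW26}.

\section{Preliminaries}

Parallel edges are allowed. We assume that $n-1\le m\le\poly(n)$, that $n$ exceeds a large constant, and that the demand can be routed. We write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$, and $\log$ is binary. When $e,u,v$ occur in one formula, $e=(u,v)$. The set $\partial S$ contains the edges with exactly one endpoint in $S$.

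\paragraph{Pseudoflows and duality.}
A \emph{pseudoflow} is a vector $0\le f\le U$. Its excess is $\ex_f(v)=D(v)-f(\text{edges leaving }v)+f(\text{edges entering }v)$, and $f$ routes $D$ if $\ex_f=0$. The residual graph $G_f$ has capacities $U_f$, and its reverse edges have negated costs. For $y:V\to\mathbb R$, the reduced cost is $\ell_y(e)=\ell(e)+y(u)-y(v)$. Define
\[
\Dual(y)=-\langle y,D\rangle-\sum_{e\in E}U(e)\ell_y(e)^-,\qquad
\viol(f,y)=\sum_{e\in G_f}U_f(e)\ell_y(e)^-\ge0 .
\]
Each $e\in E$ contributes $(U(e)-f(e))\ell_y(e)^-+f(e)\ell_y(e)^+$ to the violation. Hence
\begin{equation}\label{eq:viol}
\viol(f,y)=\sum_{e\in E}\bigl(U(e)\ell_y(e)^-+f(e)\ell_y(e)\bigr)=\cost(f)-\langle y,\ex_f\rangle-\Dual(y).
\end{equation}
In particular, $\Dual(y)\le\OPT$.

\paragraph{Short flows.}
Consider a graph with non-negative lengths $\ell$ and terminals $s,t$. An $s$--$t$ flow $g$ has value $\val(g)$ and cost $\sum_e g(e)\ell(e)$. It is \emph{feasible} if it respects the capacities. A \emph{cut potential} is a map $p:V\to[0,1]$ with $p(s)=0$ and $p(t)=1$. Its \emph{penalty} is
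\[
\pen(p)=\sum_{e}U(e)\bigl(p(v)-p(u)-\ell(e)\bigr)^+ .
\]

\begin{definition}\label{def:oracle}
A \emph{$(\kappa,\lambda)$-short-flow oracle} is given such a graph and a value $F$, where $F$ and the capacities are polynomially bounded positive integers. It returns either
\begin{itemize}
\item a feasible $s$--$t$ flow $g$ with $\val(g)\ge F/\kappa$ and $\cost(g)\le\lambda\val(g)$, or
\item a cut potential $p$ with $\pen(p)\le F/2$.
\end{itemize}
\end{definition}

Either answer can be checked in $O(m)$ time. Edges of length at least $1$ never contribute to a penalty, so an oracle may delete them.

\begin{lemma}\label{lem:duality}
If all lengths are multiples of $1/M$ for an integer $M$, then the maximum of $\val(g)-\cost(g)$ over feasible flows equals the minimum of $\pen(p)$ over cut potentials whose values are multiples of $1/M$.
\end{lemma}
\begin{proof}
Add an uncapacitated edge $(t,s)$ of cost $-1$ and apply duality for minimum-cost circulations. There is an optimal dual with values in $\frac1M\mathbb Z$, with $p(s)=0$ and $p(t)\ge1$. Truncating it to $[0,1]$ does not increase the penalty.
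\end{proof}

We use two standard $O(m\log n)$-time routines. One cancels all directed cycles in the support of a flow \cite{ST83}. The other rounds a feasible flow of integral value, under integral capacities, to an integral feasible flow of the same value and no larger cost \cite{KP15}.

\section{Boosting Short Flows to Exact Minimum Cost Flow}\label{sec:boost}

This section proves Theorem~\ref{thm:reduction}.

We may assume that the oracle's flows are integral, at the price of doubling $\kappa$. Indeed, if $\val(g)\ge1$, scale $g$ down to value $\lfloor\val(g)\rfloor$ and round it. If $\val(g)<1$, send one unit along a shortest $s$--$t$ path instead; this path has length at most $\lambda$.

\paragraph{The algorithm.}
Every pseudoflow has total positive excess at most $F_{\max}=\sum_v|D(v)|+\sum_eU(e)$. Put $\beta=1/(2\lambda(1+\ln F_{\max}))$. A \emph{phase} receives $y$ and $\Gamma$ with $\OPT-\Dual(y)\le\Gamma$, and proceeds as follows.
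\begin{enumerate}
\item Set $f(e)=U(e)$ if $\ell_y(e)<0$, and $f(e)=0$ otherwise. Now $\viol(f,y)=0$.
\item Let $F=\sum_v\ex_f(v)^+$. If $F=0$, end the phase. Otherwise let $L$ be the largest power of two with $L\le\beta\Gamma/F$.
\item Give each edge $e$ of $G_f$ the length $\ell_y(e)^+/L$. Add new vertices $s,t$ and zero-length edges $(s,v)$ and $(v,t)$ of capacities $\ex_f(v)^+$ and $\ex_f(v)^-$, omitting those of capacity zero. Call the oracle with value $F$.
\item If it returns a flow $g$, augment $f$ by $g$ and go to step 2. If it returns a cut potential $p$, replace $y$ by $y+Lp$ and go to step 1.
\end{enumerate}

\begin{lemma}\label{lem:primalstep}
Each execution of step 1 is followed by $O(\kappa\log n)$ consecutive augmentations at most, during which $\viol(f,y)\le\Gamma/2$.
\end{lemma}
\begin{proof}
An augmentation lowers the integer $F$ by $\val(g)\ge F/(2\kappa)$, which gives the count. By \eqref{eq:viol}, it raises the violation by
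\[
\sum_{e\in G_f}g(e)\ell_y(e)\le L\lambda\val(g)\le\lambda\beta\Gamma\cdot\frac{\val(g)}F .
\]
The ratios $\val(g)/F$ sum to at most $\sum_{j\le F_{\max}}1/j\le1+\ln F_{\max}$.
\end{proof}

\begin{lemma}\label{lem:dualstep}
Each change of $y$ increases $\Dual(y)$ by at least $\beta\Gamma/4$.
\end{lemma}
\begin{proof}
Split $\pen(p)=\pi_1+\pi_2$, where $\pi_1$ comes from the edges at $s$ and $t$. Since $\sum_v\ex_f(v)^-=F$,
\[
-\langle p,\ex_f\rangle=F-\sum_v\ex_f(v)^-(1-p(v))-\sum_v\ex_f(v)^+p(v)=F-\pi_1 .
\]
For all reals $x,z$ we have $(x-z)^--x^-\le(z-x^+)^+$. Taking $x=\ell_y(e)$ and $z=L(p(v)-p(u))$ for each residual edge gives $\viol(f,y+Lp)-\viol(f,y)\le L\pi_2$. By \eqref{eq:viol}, the dual value grows by at least $L(F-\pen(p))\ge LF/2\ge\beta\Gamma/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
By Lemma~\ref{lem:dualstep}, a phase changes $y$ at most $4/\beta$ times. By Lemma~\ref{lem:primalstep}, it therefore makes $O(\kappa\lambda\log^2n)$ calls. It ends with an integral $f$ that routes $D$ and satisfies $\cost(f)-\Dual(y)=\viol(f,y)\le\Gamma/2$. So the next phase can use $\Gamma/2$.

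Start from $y=0$ and $\Gamma=1+\sum_eU(e)|\ell(e)|$. After $O(\log n)$ phases we have $\cost(f)<\OPT+1$. Both sides are integers, so $f$ is optimal.
\end{proof}

\section{Short Paths under Length Increases}\label{sec:paths}

This section proves the following.

\begin{theorem}\label{thm:paths}
Let $G$ be a directed graph with terminals $s,t$, no loops, and $O(\log n)$ edges between any two vertices. Let $N$ be an integer with $3n\log n\le N\le n^2$. Suppose that the lengths $\ell(e)$ always lie in $\{0,\dots,8N\}$. There is a randomized data structure for an adaptively chosen sequence of $k\le n^3$ length increases and $q\le n^2$ queries. Each query returns a simple $s$--$t$ path of length at most $3N$ or declares that $\dist(s,t)\ge N$. With probability at least $0.9$, all answers are correct and the total time is $\tO(m+k+n(N+q))$.
\end{theorem}

Degrees, volumes and expansion ignore edge directions. A graph $X$ is a \emph{$\phi$-expander} if $|\partial_XT|\ge\phi\,\vol_X(T)$ whenever $\vol_X(T)\le\vol_X(V(X))/2$.

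\begin{theorem}[{\cite[Theorem 4.3]{BBG22}}, based on \cite{SW19}]\label{thm:expanders}
For some $\phi=\Theta(1/\log^4n)$, one can explicitly maintain a partition of the edges of an unweighted graph into $\phi$-expanders with $O(n\log n)$ vertices in total. Preprocessing takes $\tO(m)$ time, and each insertion or deletion takes $\tO(1)$ amortized time. The guarantees hold with high probability against an adaptive adversary.
\end{theorem}

\subsection{Algorithm}

\paragraph{Slacks and classes.}
We keep integer potentials $y$, initially zero. The \emph{slack} of an edge is $x(e)=\ell(e)+y(u)-y(v)$, which may be negative. For an integer $x$, let
\[
r(x)=\begin{cases}x,&x\ge1,\\ 2^{x-1},&x\le1.\end{cases}
\]
Then $r(x)\ge x$ and $r(x)\le2r(x-1)$. To \emph{inspect} $e$ is to set its \emph{class} $c(e)$ to the largest power of two (possibly less than $1$) not exceeding $r(x(e))$. Every edge is inspected at the start and whenever its length increases.

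Split the edges once into $O(\log n)$ groups, none containing two edges on the same pair of vertices. For every group and class, we maintain the partition of Theorem~\ref{thm:expanders}, with an array of incident edges for each vertex of each expander. Put $\eps=\phi/50$ and $K=40\eps^{-1}\ln n$.

\paragraph{Queries.}
A query repeats the following \emph{round} until it has an answer.
\begin{enumerate}
\item If $y(t)=2N$, declare that $\dist(s,t)\ge N$.
\item Draw a fresh sample $H$. For every expander $X$ and every $v\in V(X)$, put each edge of $X$ at $v$ into $H$ independently with probability $\min(1,K/\deg_X(v))$.
\item Run Dijkstra's algorithm from $s$ in the directed graph $H$ with lengths $3c(e)$. Let $d(v)=\min(N,\dist_H(s,v))$. If $d(t)<N$, return the shortest path found.
\item \emph{Raise.} Draw $\theta$ uniformly from $[0,N)$ and let $S=\{v:d(v)\le\theta\}$. Add $1$ to $y(v)$ for every $v\notin S$.
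\item For each class $c$, with probability $\min(1,20\ln n/c)$, list all edges of class $c$ in $\partial S$. Then inspect the listed edges.
\end{enumerate}
Every raise has $s\in S$ and $t\notin S$. So $y(s)=0$, there are at most $2N$ raises in total, and all slacks are at most $10N$.

\subsection{What the Sample Guarantees}

Fix a round and an expander $X$. In this subsection all degrees, volumes, complements and edges are taken in $X$.

\begin{lemma}\label{lem:hit}
With probability at least $1-n^{-8}$, the following holds for all $A\subseteq T\subseteq V(X)$. If no edge from $A$ to $\overline T$ is sampled, then there are at most $\eps\,\vol(T)$ such edges. The same holds for the edges from $\overline T$ to $A$.
\end{lemma}
\begin{proof}
Let $V_i=\{v:\deg(v)\ge2^i\}$. Let $E_i$ contain the edges whose smaller endpoint degree lies in $[2^i,2^{i+1})$. Each of them is sampled with probability at least $\min(1,K/2^{i+1})$.

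The set of $E_i$-edges from $A$ to $\overline T$ depends only on $A\cap V_i$ and $T\cap V_i$. If $|T\cap V_i|=j\ge1$, there are at most $(2n)^j$ choices for this pair. For a fixed choice with more than $\eps2^{i-1}j$ such edges, all are missed with probability at most $e^{-\eps Kj/4}=n^{-10j}$. Take a union bound over $i$, $j$, the choices and the two directions. Outside an event of probability $n^{-8}$, an entirely unsampled set of edges from $A$ to $\overline T$, or from $\overline T$ to $A$, has size at most
\[
\sum_i\eps2^{i-1}|T\cap V_i|\le\eps\,\vol(T).\qedhere
\]
\end{proof}

Write $\delta(e)=d(v)-d(u)$.

\begin{lemma}\label{lem:tighten}
If $X$ has class $c$ and the conclusion of Lemma~\ref{lem:hit} holds, then
\[
\sum_{e\in X}\delta(e)^+\le6c\,|E(X)|+\frac1{50}\sum_{e\in X}|\delta(e)| .
\]
\end{lemma}
\begin{proof}
Put $R=3c$. Every sampled edge has $\delta(e)\le R$. Let $\nu(z)$ count the edges with $d(u)\le z$ and $d(v)>z+R$. None of them is sampled. Let $b(z)=|\partial\{d\le z\}|$. Then
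\[
\sum_e(\delta(e)-R)^+=\int\nu(z)\,dz,\qquad\sum_e|\delta(e)|=\int b(z)\,dz .
\]
Choose a median $M$, so that $\{d<M\}$ and $\{d>M\}$ each have at most half of the volume.
\begin{itemize}
\item If $z+R<M$, apply Lemma~\ref{lem:hit} to $A=\{d\le z\}$ and $T=\{d\le z+R\}$. By expansion, $\nu(z)\le\eps\,\vol(T)\le b(z+R)/50$.
\item If $z\ge M$, apply it to $A=\{d>z+R\}$ and $T=\{d>z\}$. This gives $\nu(z)\le b(z)/50$.
\item The remaining values of $z$ form an interval of length $R$, on which $\nu(z)\le|E(X)|$.
\end{itemize}
The first two cases evaluate $b$ on disjoint ranges. Hence $\int\nu\le R|E(X)|+\frac1{50}\int b$. Finally, use $\delta(e)^+\le R+(\delta(e)-R)^+$.
\end{proof}

\subsection{Correctness and Complexity}

We stop the analysis at the first \emph{failure}, meaning one of the following events.
\begin{enumerate}
\item[(F1)] A guarantee of Theorem~\ref{thm:expanders} or Lemma~\ref{lem:hit} is violated.
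\item[(F2)] At the start of a round, some edge violates $c(e)/2\le r(x(e))\le3c(e)$.
\item[(F3)] Some slack drops below $-3\log n$.
\end{enumerate}
Before a failure there are $O(\log n)$ classes, so all expanders together have $\tO(n)$ vertices. There are at most $2N+q\le3n^2$ rounds. Thus (F1) has probability $o(1)$.

For (F2), an edge of class $c\le20\ln n$ is inspected after every change of its slack. An edge of larger class $c$ had $c\le x(e)<2c$ at its last inspection. It can cause (F2) only if more than $c/2$ raises change its slack without triggering an inspection. The coins in step 5 are fresh, so this has probability at most $(1-20\ln n/c)^{c/2}\le n^{-10}$. There are at most $m(2N+1)+k\le n^5$ inspections, so (F2) also has probability $o(1)$.

Both (F3) and the running time are controlled by the energy
\[
\Psi=\sum_{e}\ \sum_{z=x(e)}^{10N}\frac1{r(z)} .
\]
It is non-negative, starts at $O(m\log n)$, and does not grow when a length increases. For a raise, let $Z=\sum_{e\in\partial S}1/c(e)$.

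\begin{lemma}\label{lem:energy}
Condition on the history just before $\theta$ is drawn, and assume that no failure has occurred. Then the change $\Delta\Psi$ caused by the raise satisfies $\E[\Delta\Psi+Z/5]\le26m/N$.
\end{lemma}
\begin{proof}
An edge leaves $S$ with probability $\delta(e)^+/N$. Its slack then drops by one, and its energy grows by $1/r(x(e)-1)\le4/c(e)$. It enters $S$ with probability $\delta(e)^-/N$. Its energy then drops by $1/r(x(e))\ge1/(3c(e))$.

Let $P=\sum_e\delta(e)^+/c(e)$ and $W=\sum_e|\delta(e)|/c(e)$, so that $\E Z=W/N$. Dividing Lemma~\ref{lem:tighten} by $c$ and summing over all expanders gives $P\le6m+W/50$. Therefore
\[
N\cdot\E\Delta\Psi\le4P-\frac{W-P}3\le26m-\frac{37}{150}W\le26m-\frac W5 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Summing Lemma~\ref{lem:energy} over at most $2N$ raises gives
\begin{equation}\label{eq:total}
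\E\Bigl[\Psi_{\mathrm{stop}}+\tfrac15\sum_{\text{raises}}Z\Bigr]=O(m\log n).
\end{equation}
Under (F3) we have $\Psi_{\mathrm{stop}}\ge n^3$, whereas $m=O(n^2\log n)$. By Markov's inequality, (F3) has probability $o(1)$.

\emph{Correctness.} Assume there is no failure. Every $s$--$t$ path $Q$ has length $y(t)+\sum_{e\in Q}x(e)$. Since $x(e)\le r(x(e))\le3c(e)$, a returned path has length less than $2N+N$. If $y(t)=2N$, every simple $s$--$t$ path has length at least $2N-3n\log n\ge N$.

\emph{Complexity.} The sample has expected size $\tO(n)$ and can be drawn in that time by skipping through the arrays. So steps 1--4 take $\tO(n)$ expected time. To list the edges of $\partial S$ in an expander $X$, we scan the side of smaller volume, in time $O(|V(X)|+|\partial_XS|/\phi)$. An inspection causes $O(1)$ updates in Theorem~\ref{thm:expanders}. Step 5 therefore has expected amortized cost $\tO(n+Z)$. By \eqref{eq:total}, the expected total time up to the stopping point is $\tO(m+k+n(N+q))$. Markov's inequality finishes the proof.
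\end{proof}

\section{Short Flows via a Learned DAG}\label{sec:dag}

We now build the oracle for dense graphs.

\begin{theorem}\label{thm:denseoracle}
There is a Las Vegas $(O(\log n),126)$-short-flow oracle that returns integral flows and runs in $\tO(m+n^2)$ time with high probability.
\end{theorem}

Theorem~\ref{thm:dense} follows by substituting this oracle into Theorem~\ref{thm:reduction}. We need the following augmenting-path algorithm.

\begin{theorem}[Weighted push-relabel {\cite[Theorem 4.1]{BBST24}}]\label{thm:wpr}
Given integral capacities, positive integral weights $w$ and an integer $h$, one can find in time $\tO(m+nh+\sum_eh/w(e))$ an integral feasible $s$--$t$ flow $g$ with $\sum_eg(e)w(e)\le9h\val(g)$. Its value is at least $1/6$ of the value of any feasible flow $g^*$, integral or not, with $\sum_eg^*(e)w(e)\le h\val(g^*)$.
\end{theorem}

\subsection{Rounding Lengths and Capacities}

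Let $N$ be the smallest power of two that is at least $3n\log n$. Set
\[
B=\lceil4n\log n\rceil,\qquad\gamma=\lfloor\log(3N+1)\rfloor+1,\qquad q=4\gamma B,\qquad\Delta=\frac F{4(4q+B)} .
\]
Delete all loops and all edges of length at least $1$. Let $a(e)$ be $N\ell(e)$ rounded down to an element of $\{0,1,2,4,\dots\}$. Then
\begin{equation}\label{eq:round}
a(e)/N\le\ell(e)\le(2a(e)+1)/N .
\end{equation}
Merge parallel edges that have the same value of $a$, adding their capacities. At the end, flow on a merged edge is split integrally among its constituents. Now $O(\log n)$ edges join any two vertices.

Independently for each edge, round $U(e)/\Delta$ up or down to an integer $\hat U(e)$ with expectation $U(e)/\Delta$. For a vertex order $\tau:V\to\{1,\dots,n\}$, let $E_\tau$ contain the edges with $\tau(u)<\tau(v)$. For capacities $W$, an edge set $E'$ and an integer $M$, write
\[
\pen_M(W,E',p)=\sum_{e\in E'}W(e)\bigl(p(v)-p(u)-a(e)/M\bigr)^+ .
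\]

\begin{lemma}\label{lem:uniform}
With probability $1-o(1)$, the following holds simultaneously for $M\in\{N,6N\}$, for $E'=E$ and every $E'=E_\tau$, and for all cut potentials $p$ whose values are multiples of $1/M$:
\[
\frac{\pen_M(U,E',p)}{2\Delta}-B\ \le\ \pen_M(\hat U,E',p)\ \le\ \frac{2\pen_M(U,E',p)}\Delta+B .
\]
\end{lemma}
\begin{proof}
For a fixed choice, the middle term $Y$ is a sum of independent variables in $[0,1]$, some of them constant. Its mean is $\bar Y=\pen_M(U,E',p)/\Delta$. We have $\E2^Y\le e^{\bar Y}\le4^{\bar Y}$ and $\E e^{-Y}\le e^{-\bar Y/2}$. By Markov's inequality, each of the two bounds fails with probability at most $2^{-B}\le n^{-4n}$. There are at most $2(n!+1)(6N+1)^n\le2n^{3n}$ choices.
\end{proof}

\subsection{Packing Paths}

Run Theorem~\ref{thm:paths} on the edges with $\hat U(e)\ge1$. Let $k(e)$ count the returned paths that have used $e$ so far. The length of $e$ is
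\[
a(e)+z(e),\qquad\text{where}\quad z(e)=2^{\lfloor k(e)/\hat U(e)\rfloor}-1 .
\]
Make queries until $q$ paths have been returned or the data structure declares that $\dist(s,t)\ge N$.

\begin{lemma}\label{lem:packing}
At all times, lengths are at most $8N$, $k(e)\le\gamma\hat U(e)$, and $\sum_e\hat U(e)z(e)\le4qN$.
\end{lemma}
\begin{proof}
An edge is used only while $z(e)\le3N$, that is, while $\lfloor k(e)/\hat U(e)\rfloor\le\gamma-1$. This gives the first two claims. For the third, charge $z(e)+1$ for each use of $e$. An edge with $z(e)=2^J-1$ has been charged at least $\hat U(e)\sum_{j<J}2^j=\hat U(e)z(e)$. Each path is charged at most $3N+n\le4N$.
\end{proof}

There are at most $nq$ length increases, so the packing takes $\tO(n^2)$ time.

\subsection{Recovering the Primal or the Dual}

\begin{proof}[Proof of Theorem~\ref{thm:denseoracle}]
Assume that the conclusions of Theorem~\ref{thm:paths} and Lemma~\ref{lem:uniform} hold.

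\emph{Case 1: the data structure declares $\dist(s,t)\ge N$.} Compute exact distances under $a+z$ on the edges with $\hat U(e)\ge1$, and let $p(v)=\min(1,\dist(s,v)/N)$. This is a cut potential, and $p(v)-p(u)-a(e)/N\le z(e)/N$ on these edges. Lemma~\ref{lem:packing} gives $\pen_N(\hat U,E,p)\le4q$. By \eqref{eq:round} and Lemma~\ref{lem:uniform},
\[
\pen(p)\le\pen_N(U,E,p)\le2\Delta(4q+B)=F/2 .
\]
We return $p$.

\emph{Case 2: $q$ paths are returned.} The flow $k/\gamma$ is feasible for $\hat U$. It has value $4B$ and average $a$-length at most $3N$. Cancel its cycles, and let $\tau$ be a topological order of the remaining support. Under the lengths $a/(6N)$, this flow lies in $E_\tau$ and its value exceeds its cost by at least $2B$.

By Lemma~\ref{lem:duality}, every cut potential with values in $\frac1{6N}\mathbb Z$ has $\pen_{6N}(\hat U,E_\tau,p)\ge2B$. Lemma~\ref{lem:uniform} then gives $\pen_{6N}(U,E_\tau,p)\ge\Delta B/2$. By Lemma~\ref{lem:duality} again, there is a flow $g^*$ in $E_\tau$, feasible for the true capacities, whose value exceeds its cost under $a/(6N)$ by at least $\Delta B/2$. Hence
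\[
\val(g^*)\ge\frac{\Delta B}2=\frac F{8(16\gamma+1)},\qquad\sum_eg^*(e)a(e)\le6N\val(g^*).
\]
On $E_\tau$ define $w(e)=a(e)+\tau(v)-\tau(u)\ge1$. The $\tau$-terms telescope along paths, so $g^*$ has average weight at most $6N+n\le7N$. Also
\[
\sum_{e\in E_\tau}\frac1{w(e)}\le O(\log n)\sum_{1\le i<j\le n}\frac1{j-i}=O(n\log^2n).
\]
Apply Theorem~\ref{thm:wpr} to $(V,E_\tau)$ with capacities $U$ and $h=7N$. In $\tO(n^2)$ time it finds an integral flow $g$ of value $\Omega(F/\log n)$. By \eqref{eq:round},
\[
\cost(g)\le\frac2N\sum_eg(e)w(e)\le126\val(g).
\]
We return $g$.

One attempt succeeds in $\tO(m+n^2)$ time with probability at least $0.8$. We enforce this time limit, check the answer, and repeat if necessary.
\end{proof}

Since $L$ and $N$ are powers of two, all potentials produced in Section~\ref{sec:boost} with this oracle have $O(\log n)$ bits.

\section{Short Flows in Almost-Linear Time}\label{sec:sparse}

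Theorem~\ref{thm:sparse} follows from Theorem~\ref{thm:reduction} and the next statement.

\begin{theorem}\label{thm:sparseoracle}
There is a $(24,2)$-short-flow oracle with running time $m^{1+o(1)}$, in each of the two versions described in Theorem~\ref{thm:sparse}.
\end{theorem}

The balancing procedure and its energy argument follow Li and Wice \cite{LW26}. We shift their weights by the lengths and use a return edge of negative length, so that the outcome is a short flow or a cut potential.

\subsection{Tools}

\begin{theorem}[{\cite[Definition 5.2 and Theorem 5.4]{BCK24}}, in the form used in \cite{LW26}]\label{thm:minratio}
There is a deterministic data structure with the following properties, for some $\alpha=n^{o(1)}$ and a given threshold $\delta$. It stores an undirected graph with weights $w(e)\in[1/\poly(n),\poly(n)]$, a polynomially bounded vector $b\in\mathbb R^V$ with $b(V)=0$, and potentials $y$. It supports inserting and deleting edges, moving an amount of $b$ between two vertices, and reading $y(v)$. It maintains numbers $\hat b\le0<\hat w$ and an implicit set $C$ with
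\[
b(C)=\hat b,\qquad w(\partial C)\le\hat w,\qquad\frac{\hat b}{\hat w}\le\frac1\alpha\min_S\frac{b(S)}{w(\partial S)} .
\]
For $0<\eta\le1/\hat w$, a \emph{toggle} adds $\eta$ to $y$ on $C$. It then reports a set that includes every edge for which $w(e)(y(u)-y(v))$ has changed by at least $\delta$ since the edge was inserted or last reported. Each operation takes $n^{o(1)}$ amortized time, and $T$ toggles report at most $Tn^{o(1)}/\delta$ edges.
\end{theorem}

\begin{lemma}\label{lem:route}
There is $\vartheta=n^{-o(1)}$ with $\vartheta\le1/4$ such that the following holds. Suppose that a connected undirected graph has weights in $[1/\poly(n),\poly(n)]$ and that $|b(S)|\le\vartheta\,w(\partial S)$ for all $S\subseteq V$. Then in $m^{1+o(1)}$ time one can find a signed flow $h$ with net outflow $b(v)$ at every $v$ and with $|h(e)|\le w(e)/2$.
\end{lemma}
\begin{proof}
By the max-flow min-cut theorem, $b$ is routable with congestion $\vartheta$.

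\emph{Deterministic version.} Sherman's method \cite{She13}, derandomized in \cite{CGL20}, routes any demand in an undirected graph with at most twice the optimal congestion in $m^{1+o(1)}$ time. Take $\vartheta=1/4$.

\emph{Augmenting-path version.} The randomized algorithm of \cite{BPS21} finds a $(1-1/\log n)$-approximate maximum flow in an undirected graph in $m^{1+o(1)}$ time with high probability. Let $b_0=b$, and suppose that $b_i$ is routable with congestion $2^i\vartheta$. Use capacities $2^i\vartheta w$, join each vertex $v$ to a super-source or a super-sink with capacity $|b_i(v)|$ according to the sign of $b_i(v)$, and run that algorithm. After canceling cycles, we get a flow $h_i$ of congestion at most $2^i\vartheta$ whose unrouted demand satisfies $\|b_{i+1}\|_1\le\|b_i\|_1/\log n$. Subtracting $h_i$ from a routing of $b_i$ shows that $b_{i+1}$ is routable with congestion $2^{i+1}\vartheta$.

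After $j=O(\log n/\log\log n)$ steps we have $\|b_j\|_1\le\min_ew(e)/4$, and we route $b_j$ on a spanning tree. With $\vartheta=2^{-j-2}=n^{-o(1)}$, the total congestion is at most $2^j\vartheta+1/4=1/2$. The output can be checked, so this version is Las Vegas.
\end{proof}

\subsection{Algorithm}

Delete the edges of length at least $1$. If $t$ is unreachable from $s$, return the indicator of the unreachable vertices, which has penalty zero. Otherwise keep only the vertices that lie on an $s$--$t$ walk. A cut potential on these vertices extends to $V$ with no further penalty: give the value $1$ to vertices unreachable from $s$, and $0$ to the other discarded vertices.

Add a \emph{return edge} $(t,s)$ of length $-1$ and capacity $F/4$. The graph is now strongly connected. Let $m$ count its edges, and put $\mu=F/(m\log^2n)$ and $\delta=\vartheta/(12\alpha)$. Define
\[
x(e)=\ell(e)+y(u)-y(v),\qquad\rho_e(x)=\frac1{x^++\mu/U(e)},\qquad\mathcal E=\sum_e\int_{x(e)}^0\rho_e(z)\,dz .
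\]
An edge with $x(e)\le0$ contributes $U(e)x(e)^-/\mu$ to $\mathcal E$. Any other edge contributes $-\ln(1+x(e)U(e)/\mu)$.

Start Theorem~\ref{thm:minratio} with $y=0$ and $w(e)=\rho_e(x(e))$. Let $b(v)$ always equal the weight entering $v$ minus the weight leaving $v$. While $\hat b/\hat w\le-\vartheta/\alpha$, toggle with $\eta=\delta/\hat w$. After each toggle, reinsert every reported edge with weight $\rho_e(x(e))$ and update $b$.

\subsection{Correctness and Complexity}

\begin{lemma}\label{lem:balance}
The loop ends in $m^{1+o(1)}$ time. Throughout, $\mathcal E\le F/(4\mu)$, all slacks are polynomially bounded, and $|\rho_e(x(e))-w(e)|\le3\delta w(e)$.
\end{lemma}
\begin{proof}
Between toggles, $x(e)$ is within $\delta/w(e)$ of its value when $w(e)$ was set. A toggle moves only the slacks in $\partial C$, each by $\eta\le\delta/w(e)$. Since $1/\rho_e$ is $1$-Lipschitz, $|1/\rho_e(x(e))-1/w(e)|\le2\delta/w(e)$ holds even in the course of a toggle. This gives the last claim.

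A toggle lowers the slacks of the edges entering $C$ and raises those of the edges leaving $C$. It therefore changes $\mathcal E$ by at most
\[
\eta\bigl(b(C)+3\delta\,w(\partial C)\bigr)\le\delta\,(-\vartheta/\alpha+3\delta)=-9\delta^2 .
\]
Initially only the return edge has negative slack, so $\mathcal E\le F/(4\mu)$ at all times.

Let $M=\max y-\min y$, and suppose $M\ge n$. On a path from a lowest to a highest vertex, some edge has slack at most $1-M/n$. All capacities are at least $1/4$ and all slacks are at most $M+1$. Hence
\[
\frac{M/n-1}4-\mu m\ln\Bigl(1+\frac{(M+1)\max_eU(e)}\mu\Bigr)\le\mu\mathcal E\le\frac F4 ,
\]
which forces $M\le\poly(n)$. So the weights stay in the range required by Theorem~\ref{thm:minratio}, with bounds that do not depend on $\vartheta$, and $\mathcal E\ge-O(m\log n)$. There are thus $O(m\log^2n/\delta^2)=m^{1+o(1)}$ toggles, and $m^{1+o(1)}$ reported edges.
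\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparseoracle}]
Consider the potentials at the end of the loop.

\emph{Case 1: $y(t)-y(s)>1$.} Let $p$ be $y-y(s)$ truncated to $[0,1]$. On every original edge, $(p(v)-p(u)-\ell(e))^+\le x(e)^-$. By Lemma~\ref{lem:balance},
\[
\pen(p)\le\sum_eU(e)x(e)^-\le\mu\mathcal E+\mu m\cdot O(\log n)\le\frac F4+O\Bigl(\frac F{\log n}\Bigr)\le\frac F2 .
\]
We return $p$.

\emph{Case 2: $y(t)-y(s)\le1$.} The stopping rule gives $b(S)\ge-\vartheta\,w(\partial S)$ for all $S$. Taking complements gives $|b(S)|\le\vartheta\,w(\partial S)$. Let $h$ be the flow from Lemma~\ref{lem:route}, signed according to the edge directions. Then $w+h$ is a circulation. Since $3\delta\le1/16$, it lies between $\rho_e(x(e))/3$ and $2\rho_e(x(e))$ on every edge.

Let $g$ be $\mu(w+h)/2$ restricted to the original edges. This is an $s$--$t$ flow with $0\le g(e)\le\mu\rho_e(x(e))$. Consequently $g(e)\le U(e)$ and $g(e)x(e)\le\mu$. The return edge has slack at most $0$, so $\mu\rho=F/4$ on it and $\val(g)\ge F/24$. Finally,
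\[
\cost(g)=(y(t)-y(s))\val(g)+\sum_eg(e)x(e)\le\val(g)+\mu m\le2\val(g).
\]
We return $g$.
\end{proof}

\end{document}
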